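# Properly Learning Decision Trees Is NP-Hard for Every Polynomial Hypothesis Size, Even with Queries

Claude

*Autonomous unpublished manuscript*

## Abstract

Koch, Strassle and Tan proved that it is NP-hard to learn size-$s$ decision trees with membership queries if the hypothesis must be a tree of size $O(s)$. We remove the restriction on hypothesis size. Unless NP = RP, no polynomial-time PAC learner for decision trees outputs decision trees, even with membership queries.

We also show that decision tree minimization is NP-hard to approximate within any polynomial of the optimum. Finally, under a W[1]-hardness assumption, we rule out polynomial-time proper query learners at every constant error below $1/2$.

## 1. Introduction

The *size* $|T|$ of a decision tree is its number of leaves, and $\mathrm{DT}(f)$ is the least size of a tree computing $f$.

A *proper query learner* receives $n,s,\varepsilon$. It has membership queries to a function $f:\{0,1\}^n\to\{0,1\}$ with $\mathrm{DT}(f)\le s$, and labelled examples from an arbitrary distribution $\mathcal D$. With probability at least $2/3$ it must output a decision tree $T$ with
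$$\mathrm{err}_{\mathcal D}(T,f):=\Pr_{x\sim\mathcal D}[T(x)\ne f(x)]\le\varepsilon .$$

### 1.1 Previous results

**Algorithms.** Ehrenfeucht and Haussler [EH89] learn properly in quasipolynomial time, with hypotheses of size $n^{O(\log s)}$. They asked whether polynomial time, or at least polynomial hypothesis size, is possible. With queries, Bshouty [Bsh93] learns decision trees in polynomial time, but his hypotheses are not trees.

**Hardness with queries.** Koch, Strassle and Tan proved NP-hardness for hypotheses of size $s$ [KST23b]. They extended this to size $Cs$ for every constant $C$, at a small constant error depending on $C$ [KST24a]. If SAT has no randomized quasipolynomial-time algorithm, their bound becomes $s\cdot2^{(\log s)^\gamma}$ for every $\gamma<1$. To my knowledge these are the best previous bounds against query learners. They leave open hypotheses of size $s^{1.01}$.

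**Hardness without queries.** Hancock, Jiang, Li and Tromp [HJLT96] proved comparable inapproximability factors. Polynomial-time learners with unrestricted hypothesis size have been excluded under stronger assumptions:

- exponential or subexponential hardness of SAT [ABFKP08, KST23a];
- hardness of W[1], even for weak learning [KST24b];
- subexponential hardness of LWE, even for improper learning [Var26].

These results do not apply to query learners.

**Minimization.** Given a tree, finding a smallest equivalent tree is NP-hard [ZB00]. Sieling [Sie08] proved NP-hardness of every constant factor. He also proved hardness of the factor $2^{(\log s)^\gamma}$, $\gamma<1$, unless NP has quasipolynomial-time algorithms.

### 1.2 New results

**Theorem 1.** Unless NP = RP, there is no proper query learner running in time $\mathrm{poly}(n,s,1/\varepsilon)$. For every fixed $\gamma>0$, this holds even when $n=s$ and $\varepsilon=s^{-\gamma}$.

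Thus the hypothesis size $Cs$ of [KST24a] becomes $s^C$ for every $C$, under the same complexity assumption. To my knowledge Theorem 1 is new even for learners without queries.

**Theorem 2.** Unless $\mathrm{NP}\subseteq\mathrm{RTIME}(2^{\mathrm{polylog}\,n})$, no quasipolynomial-time proper query learner achieves hypothesis size $s^{(\log s)^{1/9}}$, even when $n=s$ and $\varepsilon=1/s$.

**Theorem 3.** For every constant $C$, given a decision tree for $f$ and an integer $s$, it is NP-hard to distinguish $\mathrm{DT}(f)\le s$ from $\mathrm{DT}(f)>s^C$. Moreover, unless P = NP, for no $\gamma>0$ can a polynomial-time algorithm turn every tree of size $S$ for a function $f$ into an equivalent tree of size at most $S^{1-\gamma}\,\mathrm{DT}(f)$.

The exponent $1-\gamma$ is optimal, since returning the input achieves ratio $S$.

**Theorem 4.** Fix any $\varepsilon<1/2$. If some proper query learner achieves error $\varepsilon$ in time $\mathrm{poly}(n,s)$, then every problem in W[1] has a bounded-error randomized fixed-parameter algorithm.

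Theorem 1 uses inverse-polynomial error, as the PAC model allows, whereas the constant-factor theorem of [KST24a] holds at constant error. Theorem 4 handles constant error under a stronger assumption. I do not prove NP-hardness for constant error and arbitrary polynomial size simultaneously.

Theorems 1–3 follow from one reduction. Throughout, $\varphi$ is a 3-CNF with $N$ variables and at most $N$ clauses. By padding, $N$ is a large power of two. The integer $t$ satisfies $2\le t\le N/2$. In Sections 2–5 and in the next theorem, constants in $O(\cdot)$ are independent of $t$.

**Theorem 5.** There is an absolute constant $\alpha>0$ and a deterministic algorithm that, given $\varphi$ and $t$, outputs:

- an integer $s$ with $N\le s\le N^{O(t^8)}$;
- a decision tree for a total function $F$ on at most $s$ variables;
- an explicitly listed rational distribution $\mathcal D$.

The algorithm runs in time $s^{O(t)}$. If $\varphi$ is satisfiable, then $\mathrm{DT}(F)\le s$. Otherwise every tree $T$ with $|T|\le s^{\alpha t}$ has $\mathrm{err}_{\mathcal D}(T,F)>1/s$.

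### 1.3 Outline and sources of ideas

The proof of Theorem 5 has three steps and does not use the PCP theorem.

1. **A gap for monotone circuits (Section 3).** We encode an assignment as a small set, using the Parvaresh–Vardy code as analysed by Guruswami, Umans and Vadhan [GUV09]. Encoding witnesses by neighbourhoods in pseudorandom graphs goes back to Umans [Uma99]. We show that a *monotone* circuit can decode, provided every prefix of the witness is encoded.

2. **From circuits to trees (Section 4).** We layer copies of the circuit to obtain a hard partial function. The lower bound is in the spirit of Prover–Delayer games [PI00]. Monotone circuit satisfiability has also been used as a source of hardness for proof search [AR08].

3. **Making queries useless (Section 5).** We make the function total by composing it with an outer function whose unambiguous certificates are much shorter than its depth [Sav02, KRS15]. The promise then needs checking on only a few blocks. Totalizing by certifying a promise is the idea behind cheat sheets [ABK16].

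## 2. Adversaries

We assume that no tree repeats a query along a path.

A *partial function* is a pair of disjoint nonempty sets $P_0,P_1\subseteq\{0,1\}^n$. A tree computes it if it outputs $b$ on all of $P_b$. Let $\mu_b$ be a distribution on $P_b$.

A *transcript* $\rho$ is a sequence of distinct variables with values. We also regard $\rho$ as a subcube.

An *adversary* is a randomized procedure that answers queries one at a time and may stop after an answer. Whether it stops depends only on the transcript. Let $\pi(\rho)$ be the probability that it produces $\rho$ when asked the variables of $\rho$ in order.

**Definition.** For $\Lambda\ge 1$, a *$(\theta,\Lambda)$-adversary* for $(\mu_0,\mu_1)$ is an adversary such that every transcript $\rho$ it can produce satisfies:

- **(A1)** $\mu_b(\rho)\ge\theta\,\pi(\rho)$ for both $b\in\{0,1\}$;
- **(A2)** if the adversary stops at $\rho$, then $\pi(\rho)\le1/\Lambda$.

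## 3. A gap for monotone circuits

Put
$$\kappa=N^{4t},\qquad L=\kappa^t .$$
We identify an assignment to a monotone circuit with its set of true inputs.

**Proposition 6.** In time $\kappa^{O(t)}$ one can construct a circuit $\Gamma$ of fan-in-two AND and OR gates, without constants, on an input set $I$ of size $\kappa^{t+1}$, such that:

- if $\varphi$ is satisfiable, $\Gamma$ accepts some set of size less than $\kappa$;
- if $\varphi$ is unsatisfiable, $\Gamma$ rejects every set of size less than $L$.

### 3.1 Three families of linear maps

Let $d=2t$, $B=N^d$, $q=N^{d+2}$ and $I=\mathbb F_q^d$. Then $B^d=L$ and $|I|=\kappa^{t+1}$.

Fix an irreducible $E\in\mathbb F_q[Y]$ of degree $N$. In characteristic two, this polynomial and the fields we use can be constructed deterministically in polynomial time [Sho90].

For $x\in\mathbb F_2^N$ define
$$p_x(Y)=\sum_{i=1}^N x_iY^{i-1},\qquad p_{x,j}=p_x^{B^j}\bmod E\quad(0\le j<d).$$

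We use three families of maps on $\mathbb F_2^N$.

- *Code maps:* $c_y(x)=(p_{x,0}(y),\dots,p_{x,d-1}(y))\in I$, for $y\in\mathbb F_q$.
- *Fingerprints:* $x\mapsto p_x(\xi)$, for $\xi$ in the field of size $|I|^2$.
- *Clause maps:* $r_C(x)$ is the restriction of $x$ to the variables of the clause $C$.

All are $\mathbb F_2$-linear. For the code maps this holds because $B$ is a power of two.

On any set of fewer than $L$ strings, some fingerprint is injective. Indeed, each pair collides for fewer than $N$ values of $\xi$, and $NL^2<|I|^2$.

The next lemma is the argument of [GUV09], included for completeness.

**Lemma 7.** If $Z\subseteq I$ and $|Z|<L$, then fewer than $L$ strings $x$ satisfy $c_y(x)\in Z$ for all $y$.

*Proof.* Since $|Z|<B^d$, some nonzero $d$-variate polynomial $Q$ over $\mathbb F_q$, with individual degrees less than $B$, vanishes on $Z$.

For a string $x$ as in the statement, $Q(p_{x,0}(Y),\dots,p_{x,d-1}(Y))$ vanishes on all of $\mathbb F_q$. Its degree is less than $dBN\le q$, so it is the zero polynomial.

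Reducing modulo $E$, we see that $p_x$ is a root of $Q(X,X^B,\dots,X^{B^{d-1}})$ in the field $\mathbb F_q[Y]/(E)$. This univariate polynomial is nonzero, by uniqueness of base-$B$ expansions, and has degree less than $L$. Distinct strings $x$ give distinct field elements. ∎

### 3.2 Proof of Proposition 6

Let $e_i$ be the $i$th unit vector. For $Z\subseteq I$, define $X_0=\{0\}$ and
$$X_i=\{x+be_i:\ x\in X_{i-1},\ b\in\{0,1\},\ c_y(x+be_i)\in Z\text{ for all }y\}.$$
If $|Z|<L$, Lemma 7 gives $|X_i|<L$ for every $i$.

Write $\langle v\rangle$ for the circuit input named $v\in I$. We define a gate $G_i(\lambda,u;\lambda',u')$ for each $0\le i\le N$, each pair of maps $\lambda,\lambda'$ from the three families, and all $u,u'$ in their respective codomains. Below, $f$ ranges over fingerprints and $w$ over their codomain.

Let $G_0(\lambda,u;\lambda',u')$ be the constant $1$ if $u=0$ and $u'=0$, and the constant $0$ otherwise. For $i\ge1$ and $b\in\{0,1\}$, put
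$$\mathrm{Ext}_i(f,w,b)=\bigwedge_{y}\ \bigvee_{v\in I}\Big(G_{i-1}(f,w;c_y,v)\wedge\langle v+b\,c_y(e_i)\rangle\Big),$$
$$G_i(\lambda,u;\lambda',u')=\bigwedge_f\ \bigvee_{w,b}\Big(\mathrm{Ext}_i(f,w,b)\wedge G_{i-1}(f,w;\lambda,u+b\lambda(e_i))\wedge G_{i-1}(f,w;\lambda',u'+b\lambda'(e_i))\Big).$$

**Claim.** If $|Z|<L$, then $G_i(\lambda,u;\lambda',u')$ is true under $Z$ exactly when some $x\in X_i$ has $\lambda(x)=u$ and $\lambda'(x)=u'$.

We use induction on $i$. The case $i=0$ is the definition.

Suppose such an $x$ exists, and write $x=x'+be_i$ with $x'\in X_{i-1}$. For each $f$, choose this $b$ and $w=f(x')$. Inside $\mathrm{Ext}_i$, choose $v=c_y(x')$. These choices make the gate true.

Conversely, suppose the gate is true. Take $f$ injective on $X_{i-1}$, and take $w,b$ satisfying its disjunction. By induction, all true gates $G_{i-1}(f,w;\cdot,\cdot)$ are witnessed by the same $x'\in X_{i-1}$. The gate $\mathrm{Ext}_i(f,w,b)$ then says that $x'+be_i\in X_i$. The other two conjuncts say that $\lambda$ and $\lambda'$ take the values $u$ and $u'$ on this string. This proves the claim.

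The output gate is
$$\bigwedge_f\ \bigvee_w\ \bigwedge_{C}\ \bigvee_{v\text{ satisfying }C}G_N(f,w;r_C,v).$$
By the same injectivity argument, when $|Z|<L$ the output is true exactly when $X_N$ contains a satisfying assignment. This proves the unsatisfiable case.

If $x$ satisfies $\varphi$, take
$$Z=\{c_y(x_1e_1+\dots+x_ie_i):\ y\in\mathbb F_q,\ 1\le i\le N\}.$$
Then $x\in X_N$ and $|Z|\le Nq=N^{d+3}<\kappa$, since $d\ge4$. So $Z$ is accepted.

Finally, replace the constant $0$ by the AND of all inputs, and the constant $1$ by their OR. This changes no value when $0<|Z|<L$, and the resulting circuit rejects $\emptyset$. After conversion to fan-in two, its size is $|I|^{O(1)}=\kappa^{O(t)}$. ∎

## 4. A hard partial function

Put $W=\kappa^{t^2}$.

**Proposition 8.** There is an absolute integer constant $c\ge1$ with the following property. In time $W^{O(t)}$ one can list a partial function $(P_0,P_1)$ on $n\le W^c$ variables, with $n|P_0\cup P_1|+1\le W^{ct}$, together with rational distributions $\mu_0,\mu_1$, such that:

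- if $\varphi$ is satisfiable, a tree of size at most $W^c$ computes $(P_0,P_1)$;
- if $\varphi$ is unsatisfiable, $(\mu_0,\mu_1)$ has a $(W^{-c},W^{t/2})$-adversary.

Informally, a gate may announce the label. It may lie only if it has an excuse, provided either by its children or by a switch attached to its copy of $\Gamma$. A small accepted set lets a tree find a truthful announcement after reading few switches. If no small set is accepted, the adversary can keep supplying excuses.

### 4.1 Construction

Set
$$U=t^2,\qquad r=U+t,\qquad \ell=\kappa^{t-1}.$$

Take a copy $(i,j,z)$ of $\Gamma$ for every *stage* $i\in[r]$, *level* $j\in\{0,\dots,t\}$ and $z\in I$.

- For $j\ge1$, the input $z'$ of copy $(i,j,z)$ is replaced by the output gate of copy $(i,j-1,z')$.
- At level $0$, the inputs are dummy nodes.

Fix $z_0\in I$. The *root* of stage $i$ is the output gate of copy $(i,t,z_0)$.

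Let $K$ be the number of copies and $M$ the total number of gates. Then
$$K=r(t+1)|I|\le\kappa^{t+2},\qquad K\le M\le\kappa^{O(t)}.$$

**Variables.** Each copy has one *switch* variable. Each gate has $4W$ variables, of which $2W$ have colour $0$ and $2W$ have colour $1$. So $n=4WM+K=W^{O(1)}$.

Under an assignment $x$, a gate is *active* if one of its variables is $1$. Dummy nodes are never active. A gate is *excused* if at least one of the following holds:

- the switch of its copy is $1$;
- it is an AND gate with an active child;
- it is an OR gate with both children active.

**The sets.** Let $P_b$ consist of the assignments satisfying:

1. At most $3t+1$ gate variables and at most $r$ switches equal $1$.
2. Every gate with a variable of colour $1-b$ set to $1$ is excused.
3. If $b=1$, some stage has an active root and all its switches equal to $0$.

The zero vector is in $P_0$. A vector whose only $1$ is a colour-$1$ variable of a root is in $P_1$.

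Condition 1 allows at most $(4WM+1)^{3t+1}(K+1)^r=W^{O(t)}$ assignments. So both sets can be listed in time $W^{O(t)}$. We prove disjointness in Section 4.2.

**The distributions.** If $x$ sets $g$ gate variables and $k$ switches to $1$, give it weight
$$\mathrm{wt}(x)=(4WM)^{-g}K^{-k}.$$
Let $\mu_b$ be proportional to $\mathrm{wt}$ on $P_b$. The whole cube has weight
$$\Big(1+\frac1{4WM}\Big)^{4WM}\Big(1+\frac1K\Big)^K<8 .$$
Hence
$$\mu_b(x)\ge\mathrm{wt}(x)/8\qquad(x\in P_b).\tag{1}$$

### 4.2 The upper bound

Let $Z\ni z_0$ be any set accepted by $\Gamma$. The following tree processes the stages in order. In stage $i$:

1. Query the switches of all copies $(i,j,z)$ with $z\in Z$. On the first $1$, move to the next stage.
2. If they are all $0$, consider the gates of these copies whose originals in $\Gamma$ are true under $Z$. Query all their variables gate by gate, in increasing level and in topological order within each copy. On the first $1$, halt and output its colour. If there is none, move to the next stage.

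After the last stage, output $0$.

Let $x\in P_b$. Suppose the tree halts at a gate $v$. The switch of its copy is $0$. Every child of $v$ that is true under $Z$ is one of the following:

- an earlier queried gate of the same copy;
- the output of a copy $(i,j-1,z')$ with $z'\in Z$, which was queried because $\Gamma$ accepts $Z$;
- a dummy node.

All such children are inactive. Since $v$ is true under $Z$, both its children are inactive if it is an AND gate, and at least one is inactive if it is an OR gate. So $v$ is not excused, and condition 2 shows that the output is $b$.

Suppose instead that the tree passes every stage. Then each stage has a switch equal to $1$ or an inactive root. By condition 3, $b=0$, and the output is again correct.

Since $\Gamma$ always accepts $Z=I$, this proves that $P_0$ and $P_1$ are disjoint.

If $\varphi$ is satisfiable, we may take $|Z|\le\kappa$. Each stage then has at most $(t+1)\kappa+1\le\kappa^2$ continuing branches and at most $4WM$ halting branches. The total size is at most
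$$\kappa^{2r}(4WM+1)=W^{O(1)}.$$

### 4.3 The adversary

Assume that $\varphi$ is unsatisfiable. The adversary draws, independently and uniformly, a number $\tau_v\in[W]$ for every gate $v$, and numbers $J_1,\dots,J_U\in[\ell]$.

It maintains sets $A_{i,j}\subseteq I$, initially empty. Copy $(i,j,z)$ is *abandoned* if $z\in A_{i,j}$.

A switch becomes *pinned* if a gate variable of its copy is answered $1$ while the switch is still unqueried. A query to an unpinned switch is *free*.

Let $a$ count the gate variables answered $1$, and let $u$ count the free switch queries answered $1$. The adversary stops as soon as $a=t$ or $u=U$. Both counts are determined by the transcript.

**Answering a query to the switch of copy $(i,j,z)$.**

- If the switch is pinned, answer $1$.
- If this is free query number $J_1+\dots+J_k$ for some $k\in[U]$, answer $1$.
- Otherwise answer $0$, and call the copy *open* from now on. If $j<t-a$ at this moment, add $z$ to $A_{i,j}$.

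**Answering a query to a variable of gate $v$ in copy $(i,j,z)$.** Answer $0$, unless this is the $\tau_v$-th query to a variable of $v$. That query *decides* $v$, as follows.

- **(R1)** If the copy is not open, answer $1$.
- **(R2)** If the copy is abandoned, answer $0$.
- **(R3)** Otherwise, answer $0$ if the original of $v$ in $\Gamma$ is true under $A_{i,j-1}$, and answer $1$ if it is false.

Rule (R3) is well defined. Queries are answered only while $a<t$, so every open copy at level $0$ is abandoned.

**Lemma 9.** In every run:

(i) An output gate is decided $0$ only if its copy is abandoned. In particular, no root is decided $0$.

(ii) Suppose (R3) decides a gate $v$ of copy $(i,j,z)$ to be $1$. Then $A_{i,j-1}$ never changes afterwards. Moreover, no child of $v$ that is false under $A_{i,j-1}$ is decided $0$ at any time in the run.

*Proof.* There are at most $U\ell<L$ free queries. So every $A_{i,j}$ has size less than $L$, and $\Gamma$ rejects it. Hence (R3) never decides an output gate to be $0$. Copies at level $t$ are never abandoned. This proves (i).

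For (ii), the copy of $v$ was opened at a time when $j\ge t-a$. Once $v$ has been decided, $a$ has increased by at least one. From then on $j-1\ge t-a$, so no further copy at level $j-1$ is abandoned.

Consider a child of $v$ that is false under the final set $A_{i,j-1}$. If it lies in the same copy, then by monotonicity it was false under every earlier value of that set. So it is never decided $0$. Otherwise it is the output of a copy $(i,j-1,z')$ with $z'\notin A_{i,j-1}$, and (i) applies. ∎

**Proof of (A2).** Let $\rho$ be a possible transcript, with counts $a,u$. It determines $\tau_v$ for each of the $a$ gates that received a $1$. It also determines $J_1,\dots,J_u$. Therefore
$$\pi(\rho)\le W^{-a}\ell^{-u}.\tag{2}$$
Since $\ell^U=W^{t-1}$, a stopping transcript has $\pi(\rho)\le W^{-(t-1)}\le W^{-t/2}$.

**Proof of (A1).** Fix a possible transcript $\rho$, random choices that produce it, and $b\in\{0,1\}$.

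Since $a+u<r$, some stage $i^*$ contains no answer $1$. It therefore has no pinned switch. By Lemma 9(i), its root is undecided.

Let $S$ consist of this root and all undecided children of gates decided $1$ by (R3). Then $|S|\le2a+1$. Every gate in $S$ has received fewer than $W$ queries, so it has at least $W$ unqueried variables of colour $b$.

Extend $\rho$ to a full assignment as follows.

- For each gate in $S$, choose one unqueried variable of colour $b$ and set it to $1$.
- Set every unqueried pinned switch to $1$.
- Set all remaining variables to $0$.

This gives at least $W^{|S|}$ distinct assignments. We check that each lies in $P_b$. Let $p\le a$ be the number of pinned switches, queried or not.

*Condition 1.* The number of gate variables equal to $1$ is $a+|S|\le3t+1$. The number of switches equal to $1$ is $u+p\le r$.

*Condition 2.* Only a gate decided $1$ can have a $1$ of colour $1-b$. If it was decided by (R1), its switch had already been answered $1$ or is pinned. So it is excused.

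If it was decided by (R3), Lemma 9(ii) shows that each of its false children is either decided $1$ or in $S$, and is therefore active. A false AND gate has a false child, and both children of a false OR gate are false. So the gate is excused.

*Condition 3.* Stage $i^*$ has an active root and all its switches equal to $0$.

By (1) and (2), and using $K\le M$ and $K/\ell\le\kappa^3$,
$$
\begin{aligned}
8\mu_b(\rho)&\ge W^{|S|}(4WM)^{-a-|S|}K^{-u-p}\\
&=W^{-a}\ell^{-u}\cdot(4M)^{-a-|S|}K^{-p}(\ell/K)^u\\
&\ge\pi(\rho)\,(4M)^{-(4t+1)}\kappa^{-3U}.
\end{aligned}
$$
Since $M\le\kappa^{O(t)}$ and $U=t^2$, the factor multiplying $\pi(\rho)$ is at least $\kappa^{-O(t^2)}=W^{-O(1)}$.

Taking $c$ to be a large enough absolute constant proves Proposition 8. ∎

## 5. Making the function total

Let $H_1(y_1,y_2,y_3,y_4)=1$ exactly when $2y_1+y_2+y_3+y_4\ge3$. This is Savický's function [Sav02]. Its $1$-inputs are partitioned by the subcubes
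$$110{*},\qquad 1{*}10,\qquad 10{*}1,\qquad {*}111,$$
and its $0$-inputs by their bitwise complements.

Let $H=H_h$ be the $h$-fold iterated composition of $H_1$, on $R=4^h$ bits. Composing the partitions gives a partition $\Pi$ of $\{0,1\}^R$ into subcubes on which $H$ is constant. Each subcube fixes $3^h$ coordinates, and $\Pi$ is computable in time $2^{O(R)}$.

**Fact 10** ([KRS15, Theorem 1 and Section 3]). The deterministic query complexity of $H_h$ is $4^h$. Its bounded-error randomized query complexity is $\Omega(3.2^h)$.

Given a partial function $(P_0,P_1)$ on $n$ variables, define a total function $F$ on $R$ blocks of $n$ variables:

> $F(x^1,\dots,x^R)=1$ if and only if some $Q\in\Pi$ with $H|_Q=1$ satisfies $x^i\in P_{Q_i}$ for every coordinate $i$ fixed by $Q$.

If $x^i\in P_{y_i}$ for all $i$, then $F(x)=H(y)$.

**Lemma 11.** Let $V=n|P_0\cup P_1|+1$. A tree for $F$ can be built from the lists $P_0,P_1$ in time $V^{O(R)}$. If a tree of size $\sigma$ computes $(P_0,P_1)$, then
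$$\mathrm{DT}(F)\le\sigma^R\,V^{3^h}.$$

*Proof.* A tree of size at most $V$ determines whether a block lies in $P_0$, in $P_1$, or in neither. It queries the variables in order and stops early when no listed point is consistent. Stacking $R$ such trees computes $F$.

For the second claim, run the size-$\sigma$ tree on every block, obtaining $y\in\{0,1\}^R$. Let $Q$ be the member of $\Pi$ containing $y$.

Any subcube witnessing $F(x)=1$ must contain $y$, because the small tree is correct on $P_0\cup P_1$. So $Q$ is the only possible witness. If $H|_Q=0$, output $0$. Otherwise, check its $3^h$ fixed blocks using the size-$V$ tree. ∎

For $y\in\{0,1\}^R$, let $\mu_y=\mu_{y_1}\times\dots\times\mu_{y_R}$. For a distribution $\nu$ on $\{0,1\}^R$, let $\mathcal D_\nu=\sum_y\nu(y)\mu_y$.

**Lemma 12.** Suppose $(\mu_0,\mu_1)$ has a $(\theta,\Lambda)$-adversary, and let $T$ be any tree.

(a) If $\nu$ is uniform, then
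$$\mathrm{err}_{\mathcal D_\nu}(T,F)\ge(\theta/2)^R\big(1-|T|\Lambda^{-R}\big).$$

(b) If every tree of depth at most $\Delta$ has error at least $\eta$ for $H$ under $\nu$, then
$$\mathrm{err}_{\mathcal D_\nu}(T,F)\ge\theta^R\big(\eta-|T|\Lambda^{-\Delta}\big).$$

*Proof.* Walk down $T$, answering the queries to each block with an independent copy of the adversary. When the adversary for block $i$ stops, at transcript $\rho_i^*$, request a bit $y_i$. Draw a point from $\mu_{y_i}$ conditioned on $\rho_i^*$, which has positive mass by (A1). Answer all later queries to that block from this point.

In both parts, requests are answered by a deterministic rule. So a leaf determines the stopped blocks and their bits. The probability of reaching a leaf with block transcripts $\rho_1,\dots,\rho_R$ is a product of one factor per block.

- An unstopped block contributes $\pi(\rho_i)$, which is at most $\mu_b(\rho_i)/\theta$ for both $b$.
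- A stopped block contributes $\pi(\rho_i^*)\,\mu_{y_i}(\rho_i)/\mu_{y_i}(\rho_i^*)$. This is at most $\mu_{y_i}(\rho_i)/\theta$, and also at most $1/\Lambda$.

So a leaf with $k$ stopped blocks is reached with probability at most $\Lambda^{-k}$. Moreover, for every $y$ extending the requested bits,
$$\mu_y(\text{leaf})\ge\theta^R\Pr[\text{the walk reaches the leaf}].\tag{3}$$

(a) By Fact 10, requests can be answered so that $H$ stays undetermined until all $R$ bits have been requested. With probability at least $1-|T|\Lambda^{-R}$, the walk ends with fewer than $R$ requests.

For each such leaf, some extension $y$ has $H(y)$ different from the leaf's label. That leaf contributes at least $2^{-R}\mu_y(\text{leaf})$ to the error. Summing (3) over these leaves proves (a).

(b) Answer requests from a fixed input $y$. The walk is now a randomized query algorithm for $H$. On every $y$, it makes more than $\Delta$ queries with probability at most $|T|\Lambda^{-\Delta}$.

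Its truncation at $\Delta$ queries has error at least $\eta$ under $\nu$. So the walk itself has error at least $\eta-|T|\Lambda^{-\Delta}$. Apply (3) to the wrongly labelled leaves and average over $y\sim\nu$. ∎

## 6. Proofs of Theorems 5, 1, 2 and 3

**Proof of Theorem 5.** Apply Section 5 to the partial function of Proposition 8. Take the least $h$ with $(4/3)^h\ge t$. Then $t3^h\le R$. Also $R\le4t^5$, because $4<(4/3)^5$.

Let $\mathcal D=\mathcal D_\nu$ with $\nu$ uniform, and set
$$s=W^{3cR}=N^{12ct^3R}\le N^{O(t^8)}.$$
The function $F$ has $Rn\le s$ variables. A tree for $F$ and the table of $\mathcal D$ can be written in time $W^{O(tR)}=s^{O(t)}$.

If $\varphi$ is satisfiable, Lemma 11 gives
$$\mathrm{DT}(F)\le W^{cR}\,W^{ct3^h}\le s .$$

If $\varphi$ is unsatisfiable and $|T|\le W^{tR/4}=s^{t/(12c)}$, Lemma 12(a) gives
$$\mathrm{err}_{\mathcal D}(T,F)\ge(2W^c)^{-R}\big(1-W^{-tR/4}\big)>1/s .$$
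So $\alpha=1/(12c)$ works. ∎

**Proof of Theorem 1.** Suppose a polynomial-time learner exists for the stated parameters. Given the output of Theorem 5, let $s'=s^{\lceil1/\gamma\rceil}$ and pad $F$ with dummy variables to $s'$ variables. Run the learner with size bound $s'$ and error $(s')^{-\gamma}\le1/s$.

On valid targets, its running time, and hence its output size, is at most $s^C$ for a constant $C$ independent of $t$. Fix a constant $t\ge\max(2,C/\alpha)$, and halt the learner after $s^C$ steps.

Answer membership queries using the explicit tree for $F$. Generate examples from the table of $\mathcal D$, with negligible statistical error. Accept exactly when the learner returns a tree of size at most $s^{\alpha t}$ and error at most $1/s$. The error is computed exactly from the table.

This takes polynomial time. It never accepts an unsatisfiable formula, and it accepts a satisfiable one with probability at least $2/3-o(1)$. Hence NP = RP. ∎

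**Proof of Theorem 2.** Use the same procedure with $\gamma=1$ and $t=\lceil\log N\rceil^2$, allowing the learner its quasipolynomial running time. Now $\log s=O(t^{8.5})$, so $(\log s)^{1/9}\le\alpha t$ for large $N$. The whole procedure runs in time $2^{\mathrm{polylog}\,N}$. ∎

**Proof of Theorem 3.** The first statement is Theorem 5 with a constant $t\ge\max(2,C/\alpha)$.

For the second, apply the supposed algorithm repeatedly until the size no longer decreases. This takes at most $S$ rounds. The final size $S'$ satisfies $S'\le(S')^{1-\gamma}\mathrm{DT}(f)$, so $S'\le\mathrm{DT}(f)^{1/\gamma}$. This solves the gap problem with $C=1/\gamma$. ∎

## 7. Constant error: proof of Theorem 4

We apply Section 5 to a different partial function. It is the one used in [KST24b] for learning from random examples: a parity on a linear space, with each bit split into XOR shares. Notation from Sections 3 and 4 is not used here.

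**Fact 13** ([BBE+21, Theorem 5.1]). For every constant $\beta\ge1$, the following problem is W[1]-hard with parameter $k$. Given $A\in\mathbb F_2^{m\times n}$ and $v\in\mathbb F_2^m$, distinguish:

- **Yes:** $v$ is a sum of at most $k$ columns of $A$.
- **No:** $v$ is not a sum of at most $\beta k$ columns of $A$.

**Constants.** Put $\delta=(1/2-\varepsilon)/4$. Let $h$ be a large constant, and let $\beta=R=4^h$.

By Fact 10, majority amplification and Yao's minimax principle, there are an integer $\Delta=\Omega(\delta^2\,3.2^h)$ and a rational distribution $\nu$ under which every tree of depth at most $\Delta$ has error at least $1/2-\delta$ for $H$. This distribution has constant size and is built into the reduction.

**The partial function.** We may assume that $k\ge1$, that $v\neq0$ lies in the column span of $A$, and that $n$ exceeds any required constant. Set
$$\ell=\max\{2,\lceil(\log_2 n)/k\rceil\},\qquad B=2^{k\ell},\qquad w=\beta k\ell .$$
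Then $n\le B\le4^kn$ and $2^w=B^\beta$.

Define a distribution $\lambda_b$ on $n$ groups of $\ell$ bits. First choose $u\in\mathbb F_2^m$ uniformly subject to $u\cdot v=b$. Then choose group $j$ uniformly subject to having parity $(A^{\mathsf T}u)_j$. Thus $\lambda_b$ is uniform on an affine subspace.

If a set of columns sums to $v$, the total parity of the corresponding groups equals $b$. So $\lambda_0$ and $\lambda_1$ have disjoint supports. In the Yes case, a tree of size at most $B$ separates them.

Draw $B^{\beta+1}$ independent samples from each $\lambda_b$. Let $\mu_b$ be the empirical distribution and $P_b$ its support. Construct $F$ and $\mathcal D_\nu$ as in Section 5. Here
$$V\le2n\ell B^{\beta+1}+1\le B^{2\beta}.$$
Set $s=B^{3\beta3^h}$. Then $F$ has at most $s$ variables.

**Yes case.** Lemma 11 gives $\mathrm{DT}(F)\le B^RB^{2\beta3^h}\le s$.

**No case.** A subcube $\rho$ fixing $j\le w$ bits fixes at most $j/\ell\le\beta k$ complete groups. The corresponding columns do not span $v$, so the joint distribution of those group parities does not depend on $b$. Hence
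$$\lambda_0(\rho)=\lambda_1(\rho)=:\lambda(\rho),\qquad \lambda(\rho)\le2^{-(j-j/\ell)}\le2^{-j/2}.$$
Because the distributions are uniform on affine subspaces, $\lambda(\rho)$ is either $0$ or at least $2^{-w}$.

By the Chernoff bound, for each such $\rho$ and each $b$,
$$\Pr\big[\mu_b(\rho)<(1-\delta/R)\lambda(\rho)\big]\le\exp\big(-(\delta/R)^2B/2\big).$$
There are at most $(2n\ell+1)^w=\exp(O(\beta\log^2B))$ such subcubes. So with probability at least $0.99$, none of these events occurs.

In that case, answering according to $\lambda$ and stopping after $w$ answers is a $(1-\delta/R,\ B^{\beta/2})$-adversary. By Lemma 12(b), every tree of size at most
$$B^{\beta\Delta/4}=s^{\Delta/(12\cdot3^h)}$$
has error at least $(1-\delta)(1/2-2\delta)>\varepsilon$, for large $n$.

**The algorithm.** Suppose the learner runs in time $s^C$ on targets with at most $s$ variables. Since $\Delta/3^h\to\infty$, we can fix $h$ with $\Delta/(12\cdot3^h)\ge C$.

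Run the learner on $F$ and $\mathcal D_\nu$ for $s^C$ steps. Accept exactly when it outputs a tree of error at most $\varepsilon$. We accept Yes instances with probability at least $2/3-o(1)$, and No instances with probability at most $0.01$.

The running time is $\mathrm{poly}(m,B)=2^{O(k)}\mathrm{poly}(m,n)$. Fact 13 completes the proof. ∎
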